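# MULTIVARIATE ISOTONIC REGRESSION: LOCAL RATE OF CONVERGENCE OF THE LEAST SQUARES ESTIMATOR

Claude

*Autonomous unpublished manuscript*

We consider the least squares estimator (LSE) of a regression function that increases in each of $d\ge3$ covariates, under a uniform random design. Its worst case global rate is $n^{1/(2d)}$, up to logarithmic factors. Block estimators converge at a point at the faster rate $n^{1/(d+2)}$, which is locally minimax, and it has been open whether the LSE does so too. We prove that it does, for every $d\ge3$ and without logarithmic factors, at interior points where the regression function is twice differentiable with positive partial derivatives. Hölder smoothness of order $2d/(d+2)$ suffices. Lipschitz continuity does not: near a ridge the error can be of order $n^{-1/(2d)}$. The proof has parallels with a strategy of Groeneboom, Maathuis and Wellner [*Ann. Statist.* (2008) **36** 1031–1063]. We control a system of local sums through its total, and we localize by a weighted bound that is uniform on a fixed neighborhood.

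**1. Introduction.** Suppose that we observe
$$Y_i=f_0(X_i)+\varepsilon_i,\qquad i=1,\dots,n,$$
where $f_0:[0,1]^d\to\mathbb R$ is *monotone*, that is, nondecreasing in each coordinate. The classical estimator of $f_0$ is the LSE $\widehat f_n$ over all monotone functions [17]. It requires no tuning parameters. We ask how accurate it is at a given point $x_0$.

For $d=1$ the local rate is $n^{1/3}$ [1]. In higher dimensions, consistency goes back to [16], and global risk bounds were obtained in [4] for $d=2$ and in [12] for general $d$. For $d\ge3$, the worst case mean squared error over bounded monotone functions is $n^{-1/d}$, up to logarithmic factors [12]. The available local theory concerns other estimators, which average over rectangles only [6, 7, 9, 13]. In particular, Han and Zhang [13] showed that such a block estimator converges at rate $n^{1/(d+2)}$ at points where all partial derivatives are positive, and that this rate is locally minimax. The corresponding question for the LSE has remained open. For $d\ge3$ we know of no pointwise bound beyond what follows from the global risk. The obstacle is that the LSE averages over arbitrary upper and lower sets, and the supremum of the noise over these sets is too large for the usual local argument.

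We show that the LSE attains the rate $n^{1/(d+2)}$ for all $d\ge3$. At a smooth point with positive partial derivatives,
$$E|\widehat f_n(x_0)-f_0(x_0)|^2=O(n^{-2/(d+2)}).$$
We also show that this can fail for Lipschitz functions.

The strategy has parallels with that of Groeneboom, Maathuis and Wellner [10], who studied a system of monotone estimators in current status data with competing risks. They first bound the sum of the components, uniformly on a fixed neighborhood and with a weight that grows away from the point. They then use a localized characterization and monotonicity to reach the individual components. Our components are the sums of the fitted values over small boxes. When one response increases, they all move in the same direction, while their total moves by at most the size of the increase. This bounds their variances without any entropy calculation. To bound the bias, we compare the LSE with an estimator in an auxiliary model, whose level sets are hyperboloids with a transitive symmetry group. A weighted uniform bound localizes the comparison.

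Several ideas are borrowed. The link between order preservation, conservation of mass and $\ell_1$ contraction is due to Crandall and Tartar [5]. The symmetry that we use is familiar from nondominated sorting [2], and Calder and Smart [3] used a symmetric auxiliary problem in a similar way for convex hull peeling. Kur, Putterman and Rakhlin [14] showed that, at the level of global minimax rates, any suboptimality of least squares comes from its bias.

The paper is organized as follows. Section 2 defines and characterizes the estimator, and Section 3 gives a consistency result. Section 4 contains the minimax lower bound (Proposition 4.1), the uniform bound (Theorem 4.3), the local rate (Theorem 4.7) and the Lipschitz counterexample (Proposition 4.10). The remaining proofs are in Section 5.

**2. The estimator.** We assume throughout that:

(a) $d\ge3$, and $X_1,\dots,X_n$ are i.i.d. uniform on $[0,1]^d$;

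(b) the errors are i.i.d. and independent of the design, with mean zero, variance $\sigma^2>0$, and $Ee^{a|\varepsilon_1|}<\infty$ for some $a>0$.

We write $|x|$ for the maximum norm and $\|x\|$ for the Euclidean norm, $\mathbf 1=(1,\dots,1)$, and $\ell(x)=\sum_jx_j$. Boxes and cubes are parallel to the axes. A set $U$ is an *upper set* if $x\in U$ and $x\le y$ imply $y\in U$. Its complement is a *lower set*. For a set $V$, $\#V$ is the number of design points in $V$, and $\sum_V$ denotes summation over these points.

Except in Propositions 4.1 and 4.10, we assume that there are $x_0\in(0,1)^d$, $p\in(0,\infty)^d$, $s\in(1,2]$ and $L>0$ such that
$$|f_0(x)-f_0(x_0)-p^{\top}(x-x_0)|\le L\|x-x_0\|^s,\qquad x\in[0,1]^d. \tag{1}$$
We replace $x_j$ by $p_j(x_j-x_{0j})$ and subtract $f_0(x_0)$ from the responses. Then $x_0=0$, the design is uniform on a box $\Omega$ with $0$ in its interior, and, with a new $L$,
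$$|f_0(x)-\ell(x)|\le L\|x\|^s. \tag{2}$$
We use three scales:
$$N=(n/\operatorname{vol}\Omega)^{1/d},\qquad \eta=N^{-1/2},\qquad h=N^{-d/(d+2)}.$$
Thus $\eta\asymp n^{-1/(2d)}$, $h\asymp n^{-1/(d+2)}$ and $h=o(\eta)$.

The positive constants $c,C$ may change between occurrences. They depend only on $d$, the error law, $s$, $L$, upper and lower bounds for the $p_j$, and a lower bound for the distance from $x_0$ to the boundary. We always take $n$ large. *Overwhelming probability* means probability at least $1-Ce^{-n^c}$.

2.1. *Definition, existence and uniqueness.* The LSE $\widehat f_n$ minimizes $\sum_i\{Y_i-f(X_i)\}^2$ over the monotone functions $f$. The vector of fitted values is a projection onto a closed convex cone, so it exists and is unique. We allow any measurable monotone interpolation with $|\widehat f_n|\le\max_i|Y_i|$.

We also need a constrained variant. Let $\mathcal G$ consist of all monotone functions on a subset of $\mathbb R^d$ that lie between two given functions, possibly infinite, and are invariant under a given group of maps, possibly trivial. An *LSE over $\mathcal G$* minimizes the sum of squares over $\mathcal G$.

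2.2. *Characterizations.* By convexity, $g\in\mathcal G$ is an LSE over $\mathcal G$ if and only if
$$\sum_i\{g(X_i)-Y_i\}\{g'(X_i)-g(X_i)\}\ge0 \tag{3}$$
for all $g'\in\mathcal G$.

LEMMA 2.1. *Let $g,g'$ be LSEs over $\mathcal G$ for responses $(Y_i)$, $(Y_i')$ at the same design points. Then*
$$\sum_i|g'(X_i)-g(X_i)|\le\sum_i|Y_i'-Y_i|.$$

PROOF. For $v>0$ let $\phi=(g'-g)_+\wedge v$. The functions
$$g+\phi=g\vee\{g'\wedge(g+v)\},\qquad g'-\phi=g'\wedge\{g\vee(g'-v)\}$$
are monotone and lie between $g\wedge g'$ and $g\vee g'$. Hence they belong to $\mathcal G$. Adding the two resulting instances of (3) gives
$$\sum(g'-g)\phi\le\sum(Y'-Y)\phi\le v\sum(Y'-Y)_+.$$
Divide by $v$ and let $v\downarrow0$ to get $\sum(g'-g)_+\le\sum(Y'-Y)_+$. Interchange the two data sets and add. □

REMARK 2.2. Lemma 2.1 explains the rate. Condition on the design, take any partition into sets $Q$, and let $S_Q=\sum_Q\widehat f_n$. Resampling one error changes the vector $(S_Q)$ in $\ell_1$, and hence in $\ell_2$, by at most the change in that error. The Efron–Stein inequality gives
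$$\sum_Q\operatorname{Var}(S_Q)\le n\sigma^2.$$
The right side is exactly the variance of the total $\sum_QS_Q=\sum_iY_i$. So, on average over cubes of side $t$, the mean of $\widehat f_n$ over a cube has variance $O(1/(nt^d))$. This is of order $t^2$ when $t\asymp h$. It remains to treat a specified location, and to bound the bias.

We now localize the characterization.

DEFINITION 2.3. A monotone function $g$ on an open cube $B$ is a *local solution* on $B$ if (3), summed over $B$, holds for every monotone $g'$ on $B$ that equals $g$ outside a compact subset of $B$.

LEMMA 2.4. *The LSE $\widehat f_n$ is a local solution on every open cube in $\Omega$. Moreover, if $\Lambda$ is a lower set, $a\in\mathbb R$ and $D=\Lambda\cap\{\widehat f_n\ge a\}$, then*
$$\sum_D(\widehat f_n-Y)\le0. \tag{4}$$

PROOF. Extend a competitor $g'$ by $\widehat f_n$ outside the cube. The extension is monotone near every point. It is therefore monotone on $\Omega$, as one sees by following the segment between two ordered points. Now apply (3). For (4), note that $\widehat f_n-v1_D$ is monotone on the design points for small $v>0$. □

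Let $T(a)=(-\eta)\vee(a\wedge\eta)$.

LEMMA 2.5. *Let $g_1,g_2$ be local solutions on $B$ for responses $Y^{(1)},Y^{(2)}$ at the same design points, and put $\phi=\{T(g_1)-T(g_2)\}_+$. Suppose that $\phi$ vanishes outside a compact subset of $B$, and that $Y_i^{(1)}\le Y_i^{(2)}$ whenever $\phi(X_i)>0$. Then $\phi=0$ at all design points in $B$.*

PROOF. Since $a-T(a)$ is nondecreasing, the functions
$$g_1-\phi=\{g_1-T(g_1)\}+T(g_1)\wedge T(g_2),$$
$$g_2+\phi=\{g_2-T(g_2)\}+T(g_1)\vee T(g_2)$$
are monotone. By (3), $\sum_B(g_1-g_2)\phi\le\sum_B(Y^{(1)}-Y^{(2)})\phi\le0$. But $g_1>g_2$ wherever $\phi>0$. □

**3. Consistency.** A *Poisson sample* is a Poisson process of intensity $N^d$, marked with independent copies of $\varepsilon_1$. For a box $R$ let
$$Z(R)=\sup_V\Big|\sum_{V\cap R}\varepsilon_i\Big|,$$
where $V$ ranges over all intersections of an upper set and a lower set. Note that $Z(R)$ increases with $R$. Bounds of the following kind are well known (see [8], Chapter 8, and [11, 12]). We prove the version that we need in Section 5.

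LEMMA 3.1. *For a Poisson sample and a box $R$ with $N^d\operatorname{vol}R=m^d$, $m\ge1$,*
$$P\{Z(R)>Cm^{d-1}\}\le Ce^{-m}.$$
*Here $C$ depends only on $d$ and the error law.*

DEFINITION 3.2. A sample is *regular* in a box if the following hold for every $l\ge h$. Each cube $Q$ of side $l$ in the box has $\#Q\ge c_*(Nl)^d$. Each box $R$ inside it with sides at most $l$ has $Z(R)\le C_*(Nl)^{d-1}$.

LEMMA 3.3. (i) *There are $c_*,C_*$, depending only on $d$ and the error law, such that our sample is regular in $\Omega$ with overwhelming probability. The same holds for a Poisson sample in any box of diameter $O(1)$.*

(ii) *Let $B\subset\Omega$ be a box with $\operatorname{vol}B\le\frac12\operatorname{vol}\Omega$. The law of the pairs $(X_i,\varepsilon_i)$ with $X_i\in B$ has a density bounded by an absolute constant with respect to the law of a Poisson sample in $B$.*

PROPOSITION 3.4. *Let $\delta_n=N^{-1/(d+1)}$. If the sample is regular in $\Omega$, then for all $x$ with $x\pm\delta_n\mathbf 1\in\Omega$,*
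$$f_0(x-\delta_n\mathbf 1)-C\delta_n\le\widehat f_n(x)\le f_0(x+\delta_n\mathbf 1)+C\delta_n.$$

PROOF. Apply (4) with $a=\widehat f_n(x)$ and $\Lambda=\{y:y\le x+\delta_n\mathbf 1\}$. The set $D$ contains $x+[0,\delta_n]^d$, so
$$a\le f_0(x+\delta_n\mathbf 1)+\frac{Z(\Omega)}{\#D}\le f_0(x+\delta_n\mathbf 1)+\frac{CN^{d-1}}{(N\delta_n)^d}.$$
The last term equals $C\delta_n$. The lower bound follows by changing the signs of the covariates, responses and errors. We call this operation *reflection*; it preserves our assumptions and regularity. □

**4. Rate of convergence.** We first recall why $n^{1/(d+2)}$ is the appropriate benchmark. We then prove a uniform bound at the slower rate $\eta^{-1}$, and use it to obtain the local rate.

4.1. *Asymptotic local minimax lower bound.* The following is a simple version of the lower bound in [13].

PROPOSITION 4.1. *Let the errors be normal, and let $f_0$ be continuously differentiable near $x_0$ with positive partial derivatives. There are monotone functions $f_n$ with $\sup|f_n-f_0|=O(n^{-1/(d+2)})$ such that*
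$$\liminf_{n\to\infty}\ n^{1/(d+2)}\inf_{U_n}\max_{f\in\{f_0,f_n\}}E_f|U_n-f(x_0)|>0,$$
*where the infimum is over all estimators.*

PROOF. Let $t=n^{-1/(d+2)}$ and $f_n(x)=f_0(x)+t\,w((x-x_0)/t)$. Here $w$ is smooth and compactly supported, $w(0)>0$, and $\nabla w$ is so small that $f_n$ is monotone. The Kullback–Leibler divergence between the two samples is $O(nt^{d+2})=O(1)$. Le Cam's two point inequality gives the result. □

4.2. *Uniform rate of convergence on a fixed neighborhood.* The next lemma says that an error much larger than $\eta$ cannot be close to a local maximum of the error.

LEMMA 4.2. *For each $b\ge1$ there is $A_0(b)$, depending also on $d$ and the error law, with the following property. Let $M\ge A_0(b)\eta$ and $Q=\{y:|y-x|<bM\}$. Suppose that:*

(i) *the sample is regular in a box containing $Q$;*

(ii) *$\psi$ is $C^1$ on $Q$ with $1/b\le\partial_j\psi\le b$ for all $j$, and $Y_i\le\psi(X_i)+\varepsilon_i$ for $X_i\in Q$;*

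(iii) *$g$ is monotone and $g\le\psi+M$ on $Q$;*

(iv) *inequality (3), summed over $Q$, holds for every monotone $g'$ with $g\wedge\psi\le g'\le g$ that equals $g$ outside a compact subset of $Q$.*

*Then $g(x)\le\psi(x)+M/2$.*

PROOF. The function $k(y)=\psi(y)+M/4+|y-x|/b$ is monotone on $Q$, and $k\ge g$ where $|y-x|\ge3bM/4$. Put $\phi=(g-k)_+$. Applying (iv) to $g'=g\wedge k$ gives
$$\sum_Q\phi^2\le\sum_Q(g-\psi)\phi\le\sum_Q\varepsilon\phi. \tag{5}$$
Now $\phi=(g\vee k)-k$ is a difference of two monotone functions with values in a common interval of length $CM$. Integrating over their level sets bounds the right side of (5) by $CMZ(Q)\le CM(NM)^{d-1}$.

Suppose that $g(x)>\psi(x)+M/2$. By monotonicity of $g$, we then have $\phi\ge M/8$ on $x+[0,M/(16db)]^d$. So the left side of (5) is at least $cM^2(NM)^d$. It follows that $NM^2\le C$, which is impossible if $A_0(b)$ is large enough. □

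By reflection, the lemma has a counterpart for lower bounds.

THEOREM 4.3. *There are constants $r_0,A_1>0$ such that, if the sample is regular in $\Omega$,*
$$\sup_{|x|\le r_0}\frac{|\widehat f_n(x)-\ell(x)|}{\eta+\|x\|^s}\le A_1. \tag{6}$$

PROOF. Let $\psi(x)=\ell(x)+2L\|x\|^s$. Since $s>1$, we can choose $r_0$ such that $\{|x|\le2r_0\}\subset\Omega$ and $1/2\le\partial_j\psi\le2$ on this cube. By (2) and Proposition 3.4,
$$\widehat f_n(x)-\psi(x)\le-L\|x\|^s+C\delta_n,\qquad |x|\le r_0.$$
Hence $M=\sup_{|x|\le r_0}(\widehat f_n-\psi)\le C\delta_n$, and $\widehat f_n<\psi$ for $r_0/2\le|x|\le r_0$.

If $M\ge A_0(2)\eta$, there is a point $x$ with $|x|<r_0/2$ and $\widehat f_n(x)>\psi(x)+M/2$. This contradicts Lemmas 2.4 and 4.2. Thus $M<A_0(2)\eta$. The lower bound follows by reflection. □

4.3. *Local rate of convergence.* In Section 4.3.1 we construct the auxiliary model. In Section 4.3.2 we bound the local sums of its estimator, and in Section 4.3.3 we transfer this bound to $\widehat f_n$. Let
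$$\varrho=c_0\eta^{2-s},$$
where $c_0\in(0,1]$ is a constant to be chosen in Section 4.3.3. Then
$$\eta=o(\varrho),\qquad (N\varrho)^{-1}=\eta^s/c_0. \tag{7}$$
The constants in Sections 4.3.1 and 4.3.2 do not depend on $c_0$, although the meaning of "$n$ large" does.

4.3.1. *A periodic model.* For $y\in(0,\infty)^d$ put $r(y)=(y_1\cdots y_d)^{1/d}$ and $\theta(y)=d\,r(y)$. Define
$$H=\{\varrho<r<7\varrho\},\qquad H'=\{2\varrho\le r\le6\varrho\}.$$
Let $\mathcal D$ be the group of positive diagonal matrices with determinant one. It preserves the order, Lebesgue measure and $\theta$, and it acts transitively on each level set of $r$. Let $\Gamma\subset\mathcal D$ be the subgroup whose diagonal entries are integer powers of 2. A fundamental domain for $\Gamma$ in $H$ is
$$F=H\cap R_\varrho,\qquad R_\varrho=[\varrho,2\varrho)^{d-1}\times(0,7^d\varrho).$$
Call a box *small* if, in each coordinate, the ratio of its upper and lower endpoints is less than 2. A small box is disjoint from its images under the nontrivial elements of $\Gamma$.

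Take a Poisson sample on $F$, with responses $Y_i=\theta(X_i)+\varepsilon_i$, and extend it to $H$ by the action of $\Gamma$. The result is a Poisson sample on the quotient $H/\Gamma$. Its law does not depend on the fundamental domain and is invariant under $\mathcal D$. Within a small box in $H$ it is an ordinary Poisson sample.

Let $\mathcal G$ be the class of $\Gamma$-invariant monotone functions $g$ on $H$ with
$$|g-\theta|\le A\eta, \tag{8}$$
where $A$ is fixed below. Let $g$ be an LSE over $\mathcal G$, the sum of squares being taken over $F$, and put $u=g-\theta$.

The fitted values exist and are unique, since they are a projection onto a polytope. Indeed, any values $g_i$ that satisfy (8) and the order constraints between orbits extend to the member
$$y\mapsto\{\theta(y)-A\eta\}\vee\max\{g_i:\gamma X_i\le y\text{ for some }\gamma\in\Gamma\}$$
of $\mathcal G$.

Cover the closure of $F\cap H'$ by finitely many small open cubes whose closures lie in $H$. We do this for $\varrho=1$ and then dilate. Each point of $F\cap H'$ then lies in one of these cubes at distance at least $c\varrho$ from its boundary. On all the cubes $1/b\le\partial_j\theta\le b$, for some $b=b(d)$. We set $A=A_0(b)$.

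Let $\mathcal E$ be the event that the sample is regular in each of these cubes, and that
$$\sup_V\Big|\sum_{V\cap F}\varepsilon_i\Big|\le C(N\varrho)^{d-1}, \tag{9}$$
with $V$ as in the definition of $Z$. By Lemma 3.3, and by Lemma 3.1 applied to $R_\varrho$, the event $\mathcal E$ has overwhelming probability.

LEMMA 4.4. *On $\mathcal E$ we have $|u|\le A\eta/2$ on $H'$, and $g$ is a local solution on every small open cube in $H'$.*

PROOF. Suppose that we modify $g$ on a compact subset of a small open cube in $H$, keeping it monotone on that cube. Repeat the modification periodically. The new function is monotone near every point of $H$. Since $H$ contains the segment between any two of its ordered points, the new function is monotone on $H$.

Consequently, Lemma 4.2 applies at each $x\in F\cap H'$, with $\psi=\theta$ and $M=A\eta$. Its cube $Q$ lies in one of the covering cubes by (7), and the competitors in (iv) satisfy (8). The same is true for the reflected lemma. This gives $|u|\le A\eta/2$ on $F\cap H'$, and hence on $H'$.

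Now let $g'$ be as in Definition 2.3, on a small open cube in $H'$. The difference $g'-g$ is bounded. For small $v>0$, the periodic extension of $g+v(g'-g)$ therefore satisfies (8), and (3) applies. □

4.3.2. *The system of local sums.* We first bound a weighted total.

LEMMA 4.5. *Let $\zeta$ be supported in $[3d\varrho,5d\varrho]$, with Lipschitz constant at most $C/\varrho$. Then*
$$\Big|E\sum_Fu\,\zeta(\theta)\Big|\le C(N\varrho)^{d-1}.$$

PROOF. By (7) and (8), $\zeta(g)$ vanishes outside $H'$. On $\mathcal E$, Lemma 4.4 shows that $g+v\zeta(g)\in\mathcal G$ for all sufficiently small $|v|$. So (3) gives
$$\sum_Fu\,\zeta(g)=\sum_F\varepsilon\,\zeta(g)=\int\zeta'(a)\sum_{F\cap\{g>a\}}\varepsilon_i\,da.$$
By (9), this is at most $C(N\varrho)^{d-1}$ in absolute value. Next,
$$\sum_F|u|\,|\zeta(g)-\zeta(\theta)|\le C\varrho^{-1}\eta^2\,\#F,$$
and the right side has expectation at most $C\varrho^{-1}N^{-1}(N\varrho)^d=C(N\varrho)^{d-1}$. Outside $\mathcal E$ we bound the sum in the lemma by $C\eta\,\#F$. This contribution is negligible, by the Cauchy–Schwarz inequality. □

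We use the Poincaré inequality for a Poisson process with intensity measure $\nu$ ([15], Theorem 18.7). If $S$ is a square integrable functional and $D_zS$ is its change when the point $z$ is added, then
$$\operatorname{Var}S\le\int E(D_zS)^2\,\nu(dz). \tag{10}$$

PROPOSITION 4.6. *For each $t\in[h,\eta]$ there is a nonrandom $\rho\in[4\varrho,5\varrho]$ with the following property. With probability at least $1-(N^dt^{d+2})^{-1}-Ce^{-n^c}$, the cube $\rho\mathbf 1+[-5t,0]^d$ contains a design point at which*
$$u\ge-C\{t+(N\varrho)^{-1}\}.$$

PROOF. Let $\delta=t/\varrho$, which tends to zero by (7). For $y\in H$ define
$$Q(y)=\prod_j[e^{-\delta}y_j,y_j],\qquad S(y)=\sum_{Q(y)}u,$$
where the sum is over the periodic sample. By (8), $S(y)$ is square integrable. By invariance under $\mathcal D$, its law depends only on $r(y)$.

Let $\mu(dy)=dy/(y_1\cdots y_d)$. Then $\mu(F)$ does not depend on $\varrho$. Since $Q(\gamma y)=\gamma Q(y)$ and $\mu$ is invariant, every bounded function $\chi$ supported in $(\varrho,7\varrho)$ satisfies
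$$\int_F\chi(r(y))\sum_{\gamma\in\Gamma}1\{\gamma x\in Q(y)\}\,\mu(dy)=\int_{[0,\delta]^d}\chi\big(r(x)e^{\ell(v)/d}\big)\,dv. \tag{11}$$
In particular, the set $V_x$ of those $y\in F$ for which $Q(y)$ meets the orbit of $x$ has $\mu(V_x)\le\delta^d$. Each box $Q(y)$ is small, and so contains at most one point of an orbit.

*The variances.* Add a point $x\in F$ with error $e$. The old estimator $g$ remains an LSE if the new response is $g(x)$. The actual new response differs from $g(x)$ by at most $|e|+A\eta$. Let $\Delta_i$ be the change in $u(X_i)$ at an old design point, and let $\Delta_i$ be the new value of $u$ at the added point. Lemma 2.1 and (8) give
$$\sum_i|\Delta_i|\le W:=|e|+2A\eta.$$
By the Cauchy–Schwarz inequality,
$$\int_F\{D_{(x,e)}S(y)\}^2\,\mu(dy)\le W\sum_i|\Delta_i|\,\mu(V_{X_i})\le W^2\delta^d.$$
Integrating (10) over $y$ now yields
$$\int_F\operatorname{Var}S(y)\,\mu(dy)\le CN^d\operatorname{vol}(F)\,\delta^d\le C(Nt)^d. \tag{12}$$

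*The means.* Let $\chi$ be the tent function of height one supported on $[4\varrho,5\varrho]$. The right side of (11) is $\delta^d\zeta(\theta(x))$, for a function $\zeta$ as in Lemma 4.5. Hence
$$\Big|\int_F\chi(r(y))\,ES(y)\,\mu(dy)\Big|\le C\delta^d(N\varrho)^{d-1}=C\,\frac{(Nt)^d}{N\varrho}. \tag{13}$$

*The choice of $\rho$.* Put $K=(N^dt^{d+2})^{1/2}$. The integral $\int_F\chi(r)\,d\mu$ is a positive constant that does not depend on $\varrho$. Average $ES-K(\operatorname{Var}S)^{1/2}$ with respect to $\chi(r)\,d\mu$, and use (12) and (13). We find a point $y$ with $\rho=r(y)\in[4\varrho,5\varrho]$ and
$$ES(y)-K\{\operatorname{Var}S(y)\}^{1/2}\ge-C(Nt)^d\{t+(N\varrho)^{-1}\}.$$
By invariance we may take $y=\rho\mathbf 1$. By Chebyshev's inequality, $S(\rho\mathbf 1)$ is at least the right side with probability at least $1-K^{-2}$.

The cube $Q(\rho\mathbf 1)$ has side between $t$ and $5t$. With overwhelming probability it contains at least $(Nt)^d/2$ design points. The largest value of $u$ at these points is at least their average, which proves the claim. □

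4.3.3. *Local rate of convergence of $\widehat f_n$.* We can now prove the main result.

THEOREM 4.7. *Assume* (a), (b) *and* (1), *and let*
$$r_n=n^{-1/(d+2)}\vee n^{-s/(2d)}.$$
*There are $c,C>0$ such that, for all $n$ and all $t\ge r_n$,*
$$P\{|\widehat f_n(x_0)-f_0(x_0)|>Ct\}\le\frac{C}{nt^{d+2}}+Ce^{-n^c}. \tag{14}$$
*In particular, if $s\ge2d/(d+2)$, then $n^{1/(d+2)}\{\widehat f_n(x_0)-f_0(x_0)\}=O_p(1)$.*

PROOF. By adjusting constants, it suffices to consider large $n$ and $t\ge h\vee\eta^s$. By reflection, it suffices to bound $\widehat f_n(0)$ from below. Theorem 4.3 covers $t>\eta$, so let $t\le\eta$, and take $\rho$ from Proposition 4.6.

*Step 1: coupling.* Let $B=\{|x|<\varrho\}$. We take $c_0$ so small that $\varrho\le r_0$ and $\operatorname{vol}B\le\frac12\operatorname{vol}\Omega$. The cube $\rho\mathbf 1+B$ is small and lies in $H'$.

Translate the design points in $B$, with their errors, to $\rho\mathbf 1+B$. Complete them to a sample on $H/\Gamma$ by an independent Poisson sample on the rest of the quotient. By Lemma 3.3(ii), every event for this periodic sample has probability at most $C$ times its probability in the model of Section 4.3.1.

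Therefore, outside an event of probability at most $C/(nt^{d+2})+Ce^{-n^c}$, the original sample is regular in $\Omega$, the event $\mathcal E$ occurs, and the conclusion of Proposition 4.6 holds. We assume this from now on. For $x\in B$ put
$$\widetilde\theta(x)=\theta(\rho\mathbf 1+x)-d\rho,\qquad \widetilde g(x)=g(\rho\mathbf 1+x)-d\rho.$$
By Lemma 4.4, for every $\tau\ge0$ the function $\widetilde g-\tau$ is a local solution on $B$ for the responses $\widetilde\theta(X_i)-\tau+\varepsilon_i$.

*Step 2: curvature.* Write $x^\perp=x-\ell(x)\mathbf 1/d$. The coordinates of $y=\rho\mathbf 1+x$ lie in $(3\varrho,6\varrho)$. Let $\bar y$ be their mean. Taylor expansion of the logarithm at $\bar y$ gives
$$\log\{\bar y/r(y)\}\ge\|x^\perp\|^2/(72d\varrho^2).$$
Since $\bar y-r(y)\ge r(y)\log\{\bar y/r(y)\}$, we obtain
$$\widetilde\theta(x)\le\ell(x)-\frac{\|x^\perp\|^2}{24\varrho},\qquad x\in B. \tag{15}$$

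*Step 3: localization.* Let $\phi=\{T(\widetilde g-\tau)-T(\widehat f_n)\}_+$, and consider $x\in B$ with $\phi(x)>0$. The constants in this step depend on neither $c_0$ nor $\tau$.

We have $\widetilde g(x)>-\eta$ and $\widehat f_n(x)<\eta$. By (8) and (6),
$$\widetilde\theta(x)\ge-(A+1)\eta,\qquad \ell(x)\le\eta+A_1(\eta+\|x\|^s).$$
Together with (15), this gives
$$|\ell(x)|+\frac{\|x^\perp\|^2}{\varrho}\le C(\eta+\|x\|^s). \tag{16}$$
Also $\|x\|\le\|x^\perp\|+|\ell(x)|$ and $\|x\|^s\le(\sqrt d\,c_0)^{s-1}\|x\|$. For small $c_0$ it follows that $\|x\|\le2\|x^\perp\|+C\eta$.

For all $v\ge0$ we have $v^s\le\eta^s+\eta^{s-2}v^2=\eta^s+c_0v^2/\varrho$. Hence there is a constant $C_1$ such that
$$\|x\|^s\le C_1\Big(\eta^s+c_0\frac{\|x^\perp\|^2}{\varrho}\Big). \tag{17}$$
Insert (17) into (16). For small $c_0$ we get $\|x^\perp\|^2\le C\eta\varrho$, and so
$$\|x\|\le C(\sqrt{\eta\varrho}+\eta)=o(\varrho).$$
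Thus $\phi$ vanishes outside a compact subset of $B$.

Now fix $c_0$, requiring also that $LC_1c_0\le1/24$, and set $\tau=LC_1\eta^s$. By (2), (15) and (17), wherever $\phi>0$,
$$f_0(x)-\widetilde\theta(x)\ge\frac{\|x^\perp\|^2}{24\varrho}-L\|x\|^s\ge-\tau.$$

*Step 4: comparison.* Both conditions of Lemma 2.5 hold with $g_1=\widetilde g-\tau$ and $g_2=\widehat f_n$. Therefore $T(\widehat f_n)\ge T(\widetilde g-\tau)$ at all design points in $B$.

Let $X_i\in[-5t,0]^d$ be the point supplied by Proposition 4.6. Since $\widetilde\theta(X_i)\ge-5dt$ and $t\ge\eta^s$, (7) gives $\widetilde g(X_i)-\tau\ge-C_2t$ for a constant $C_2$. If $C_2t<\eta$, then
$$\widehat f_n(0)\ge\widehat f_n(X_i)\ge-C_2t.$$
Otherwise (6) gives $\widehat f_n(0)\ge-A_1\eta\ge-A_1C_2t$. This proves (14). □

COROLLARY 4.8. *Under the conditions of Theorem 4.7,*
$$E|\widehat f_n(x_0)-f_0(x_0)|^q=O(r_n^q),\qquad 0<q<d+2.$$
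*If $f_0$ is $C^2$ on $[0,1]^d$ with positive partial derivatives, then for every compact $\mathcal K\subset(0,1)^d$,*
$$E\int_{\mathcal K}(\widehat f_n-f_0)^2=O(n^{-2/(d+2)}).$$

PROOF. For a regular sample the error is bounded, by (6). On this event we integrate (14) over a bounded range of $t$ and use $nr_n^{d+2}\ge1$. The complementary event contributes a negligible amount, by $|\widehat f_n|\le\max_i|Y_i|$ and the Cauchy–Schwarz inequality. For the last statement, (1) holds with $s=2$, and the constants are uniform in $x_0\in\mathcal K$. □

REMARK 4.9. Theorem 4.3 plays the part of Theorem 4.10 in [10]. Step 3 needs it throughout $B$, which is much larger than the scales $h$ and $\eta$. Its weight is dominated by the curvature term in (15), and this is what confines the comparison.

The LSE is equivariant under increasing transformations of the individual covariates. Theorem 4.7 therefore extends to designs with independent coordinates whose densities are positive, and Lipschitz near the coordinates of $x_0$. The proof does not cover lattice designs or dependent coordinates, which lack the symmetry group $\mathcal D$. It gives no limiting distribution, and it does not exclude an even faster rate at a fixed smooth function.

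4.4. *Lipschitz regression functions.* For a Lipschitz function, a local average has error $O_p(n^{-1/(d+2)})$ at every point. This is false for the LSE, even if the function increases at a positive rate in each coordinate.

PROPOSITION 4.10. *Assume* (a) *and* (b), *and let $f_0(x)=\min_jx_j+\beta\ell(x)$. If $\beta>0$ is sufficiently small, there are $c>0$ and nonrandom points $x_n\to\frac12\mathbf 1$ such that*
$$\liminf_{n\to\infty}P\{|\widehat f_n(x_n)-f_0(x_n)|\ge cn^{-1/(2d)}\}>0.$$

Thus the second term of $r_n$ has the right form at the endpoint $s=1$. We do not know whether it is sharp for $1<s<2d/(d+2)$.

**5. Technical proofs.**

PROOF OF LEMMA 3.1. Each set $V$ is a difference of two nested upper sets, so it suffices to consider upper sets $U$. Rescale the coordinates so that $R=[0,2^J)^d$ with $m\le2^J<2m$. The intensity is then at most one. Put $M_k=2^{J-k}$.

Call a half-open dyadic cube *full*, *empty* or *cut* according as it lies in $U$, misses $U$, or does neither. If a cube of side $2^k$ meets $U$, its translate by $2^k\mathbf 1$ is full. Each diagonal of cubes therefore contains at most one cut cube, and at most $dM_k^{d-1}$ cubes of side $2^k$ are cut.

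Only the children of cut cubes can differ in type from their parents. At most $2dM_k^{d-1}$ such children have side $2^k$. So the number of possible patterns of types, for all cubes of side at least $2^k$, is at most
$$\prod_{j=k}^J3^{2dM_j^{d-1}}\le\exp(C_3M_k^{d-1}).$$

Let $B_k$ be the union of the maximal full cubes of side $2^k$, and let $B_*$ be the union of the cut unit cubes. Then $U\cap R$ is the disjoint union of $B_0,\dots,B_J$ and a subset of $B_*$. Moreover,
$$\operatorname{vol}B_k\le Cm^{d-1}2^k,\qquad \operatorname{vol}B_*\le Cm^{d-1}.$$

For a fixed set $G$ and $|v|\le c$, assumption (b) gives $\log E\exp(v\sum_G\varepsilon_i)\le Cv^2\operatorname{vol}G$. Consequently,
$$P\Big\{\Big|\sum_G\varepsilon_i\Big|>C\big(\sqrt{z\operatorname{vol}G}+z\big)\Big\}\le2e^{-z},\qquad z>0.$$
Apply this to every possible $B_k$, with $z=z_k=(C_3+1)M_k^{d-1}+m$. Outside an event of probability at most $Ce^{-m}$, and simultaneously for all $U$,
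$$\sum_{k=0}^J\Big|\sum_{B_k}\varepsilon_i\Big|\le C\Big\{m^{d-1}\sum_{k=0}^J2^{-k(d-2)/2}+m^{(d+1)/2}+\sum_{k=0}^Jz_k\Big\}\le Cm^{d-1}.$$
The last inequality uses $d\ge3$.

Finally, $P\{\sum_G|\varepsilon_i|>z\}\le\exp(C\operatorname{vol}G-cz)$. There are at most $\exp(Cm^{d-1})$ possibilities for $B_*$. Hence $\sum_{B_*}|\varepsilon_i|\le Cm^{d-1}$ for all of them, with probability at least $1-e^{-m}$. □

PROOF OF LEMMA 3.3. (i) Extend the Poisson sample to $\mathbb R^d$. A cube of side $l$ contains a dyadic cube of side at least $l/4$. A box with sides at most $l$ is covered by $2^d$ dyadic cubes with a common side in $[l,2l)$. It therefore suffices to check polynomially many dyadic cubes, each of side at least $h/4$. Since $Nh=N^{2/(d+2)}$, the Poisson lower tail bound and Lemma 3.1 give the claim.

Our sample has the law of a Poisson sample in $\Omega$ conditioned on $\#\Omega=n$. This event has probability at least $cn^{-1/2}$, so the claim holds for our sample too.

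(ii) Given $\#B$, the two samples have the same law. Let $q=\operatorname{vol}B/\operatorname{vol}\Omega$, and let $\pi_a$ be the Poisson mass function with mean $a$. For $k\le n$, the ratio of the two probabilities of $\{\#B=k\}$ is $\pi_{n(1-q)}(n-k)/\pi_n(n)$. By Stirling's formula this is bounded for $q\le1/2$. □

PROOF OF PROPOSITION 4.10. Move the origin to $\frac12\mathbf 1$ and subtract a constant, so that again $f_0(x)=\min_jx_j+\beta\ell(x)$. Let $N=n^{1/d}$, $\eta=N^{-1/2}$ and $m=\lceil N\eta\rceil$. Put $\kappa=(d+3)\beta$, and assume $\kappa\le1$. The events below concern only the sample in $[-\eta,\eta]^d$. By Lemma 3.3(ii), we may verify that their probabilities tend to one under Poisson sampling.

Divide $[0,\eta)^d$ into $m^d$ equal half-open cubes, indexed by $k\in\{1,\dots,m\}^d$. Select all cubes with $\ell(k)<m$, and those with $\ell(k)=m$ whose errors have a negative sum. Let $\Lambda$ be the lower set that they generate. Then $\Lambda\cap[0,\eta]^d$ is the union of the selected cubes.

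The cubes with $\ell(k)<m$ contribute $O_p(m^{d/2})=o_p(m^{d-1})$ to the sum of the errors. The $\binom{m-1}{d-1}$ cubes with $\ell(k)=m$ make independent contributions, with bounded variances and means at most $-c$. So, with probability tending to one,
$$\sum_{\Lambda\cap[0,\eta]^d}\varepsilon_i\le-c_1m^{d-1}, \tag{18}$$
where $c_1>0$ does not depend on $\beta$.

The set $[-\kappa\eta,\eta]^d\setminus[0,\eta]^d$ is a disjoint union of $d$ boxes $R_j$, each of volume between $\kappa\eta^d$ and $2^d\kappa\eta^d$. By Lemma 3.1 and the law of large numbers, with probability tending to one,
$$\sum_jZ(R_j)\le C\beta^{1-1/d}m^{d-1},\qquad \#[-\eta,\eta]^d\le Cm^d, \tag{19}$$
where $C$ does not depend on $\beta$.

Suppose that (18) and (19) hold, and that $|\widehat f_n-f_0|\le\beta\eta$ on $[-\eta,\eta]^d$. Put $D=\Lambda\cap\{\widehat f_n\ge-\beta\eta\}$. Since $\widehat f_n(0)\ge-\beta\eta$, the set $D$ contains $\Lambda\cap[0,\eta]^d$.

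Let $z$ have one coordinate equal to $-\kappa\eta$ and all others equal to $\eta$. Then
$$\widehat f_n(z)\le-\kappa\eta+(d+1)\beta\eta<-\beta\eta.$$
By monotonicity, $D\subset[-\kappa\eta,\eta]^d$. Now (4), (18), (19) and $\eta m\le2$ give
$$0\le\sum_D\varepsilon_i+\beta\eta\,\#D\le\big(-c_1+C\beta^{1-1/d}+C\beta\big)m^{d-1}.$$
This is a contradiction for small $\beta$.

Fix such a $\beta$. With probability tending to one, $|\widehat f_n-f_0|>\beta\eta$ at some point of $[-\eta,\eta]^d$. Since $\widehat f_n$ is monotone and $f_0$ is Lipschitz, the error then exceeds $\beta\eta/2$ on a cube of side $c\eta$ inside $[-2\eta,2\eta]^d$. By Fubini's theorem, there is a nonrandom point $x_n$ in the latter cube at which the error exceeds $\beta\eta/2$ with probability bounded away from zero. □

## REFERENCES

[1] BRUNK, H. D. (1970). Estimation of isotonic regression. In *Nonparametric Techniques in Statistical Inference* 177–197. Cambridge Univ. Press.

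[2] CALDER, J., ESEDOḠLU, S. and HERO, A. O. (2014). A Hamilton–Jacobi equation for the continuum limit of nondominated sorting. *SIAM J. Math. Anal.* **46** 603–638.

[3] CALDER, J. and SMART, C. K. (2020). The limit shape of convex hull peeling. *Duke Math. J.* **169** 2079–2124.

[4] CHATTERJEE, S., GUNTUBOYINA, A. and SEN, B. (2018). On matrix estimation under monotonicity constraints. *Bernoulli* **24** 1072–1100.

[5] CRANDALL, M. G. and TARTAR, L. (1980). Some relations between nonexpansive and order preserving mappings. *Proc. Amer. Math. Soc.* **78** 385–390.

[6] DENG, H., HAN, Q. and ZHANG, C.-H. (2021). Confidence intervals for multiple isotonic regression and other monotone models. *Ann. Statist.* **49** 2021–2052.

[7] DENG, H. and ZHANG, C.-H. (2020). Isotonic regression in multi-dimensional spaces and graphs. *Ann. Statist.* **48** 3672–3698.

[8] DUDLEY, R. M. (1999). *Uniform Central Limit Theorems.* Cambridge Univ. Press.

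[9] FOKIANOS, K., LEUCHT, A. and NEUMANN, M. H. (2020). On integrated $L^1$ convergence rate of an isotonic regression estimator for multivariate observations. *IEEE Trans. Inform. Theory* **66** 6389–6402.

[10] GROENEBOOM, P., MAATHUIS, M. H. and WELLNER, J. A. (2008). Current status data with competing risks: Consistency and rates of convergence of the MLE. *Ann. Statist.* **36** 1031–1063.

[11] HAN, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. *Ann. Statist.* **49** 2642–2671.

[12] HAN, Q., WANG, T., CHATTERJEE, S. and SAMWORTH, R. J. (2019). Isotonic regression in general dimensions. *Ann. Statist.* **47** 2440–2471.

[13] HAN, Q. and ZHANG, C.-H. (2020). Limit distribution theory for block estimators in multiple isotonic regression. *Ann. Statist.* **48** 3251–3282.

[14] KUR, G., PUTTERMAN, E. and RAKHLIN, A. (2023). On the variance, admissibility, and stability of empirical risk minimization. In *Advances in Neural Information Processing Systems* **36**.

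[15] LAST, G. and PENROSE, M. (2018). *Lectures on the Poisson Process.* Cambridge Univ. Press.

[16] ROBERTSON, T. and WRIGHT, F. T. (1975). Consistency in generalized isotonic regression. *Ann. Statist.* **3** 350–362.

[17] ROBERTSON, T., WRIGHT, F. T. and DYKSTRA, R. L. (1988). *Order Restricted Statistical Inference.* Wiley, Chichester.
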